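# Hard-Edge Universality in Chiral Random Matrix Theory with Arbitrary Smooth Weights

Claude

*Autonomous unpublished manuscript*

**Abstract.** Applications of chiral random matrix theory assume that the smallest singular values do not depend on the statistical weight once the chiral condensate is fixed. Existing proofs need special structure, such as a single-trace potential or independent entries. We prove this universality for every weight whose logarithm has a Lipschitz gradient, with a constant of the same order as for the Gaussian. No rotation invariance, independence, convexity, analyticity or finite moments are assumed. The three chiral ensembles are treated together, for any index and any number of quarks. We show that the Banks–Casher condensate always exists. If it is positive, the microscopic spectrum is the Bessel process with exactly this scale. If it vanishes, the microscopic spectrum is empty. The generating function of the supersymmetry method converges to its Gaussian limit as well. Examples include two-sided correlated ensembles with non-Gaussian weights, Lorentz ensembles, and weights without any symmetry.

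*Keywords: chiral random matrix theory, hard edge, universality, Banks–Casher relation, correlated Wishart matrices, dependent entries*

## 1. Introduction

Rectangular random matrices entered statistics with Wishart [1]. Shuryak and Verbaarschot [2, 3] later proposed that their smallest singular values describe the lowest eigenvalues of the QCD Dirac operator. The only parameter in this description is the chiral condensate, which the Banks–Casher relation [4] identifies with the level density at the origin. A recent survey of this hard edge is Ref. [5].

The weight used in calculations is nearly always Gaussian, and the justification is universality. For single-trace potentials, universality was derived in Refs. [6, 7]. It was proved by Riemann–Hilbert methods [8, 9] and, for convex polynomials and all $\beta\ge1$, by tridiagonal models [10]. For independent entries it is due to Tao and Vu [11]. Sparse matrices and sums of rotation invariant matrices were treated in Ref. [12]. Correlated Wishart matrices were studied in Refs. [13, 14], deterministic preconditioning in Ref. [15], and Gaussian matrices with a temperature term in Ref. [16]. In the bulk, there are results for entries with decaying correlations [17] and for weakly coupled multi-matrix models [18]. Loop equations were recently shown to characterize the bulk and soft-edge limits [19].

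Kaymak, Kieburg and Guhr [20] addressed arbitrary rotation invariant chiral weights. Their projection formula turns an average of ratios of determinants into an integral over a small supermatrix, and they proposed it as a tool for questions of universality. The weight in superspace is itself a large integral, however, and the microscopic limit was taken only in examples. Their formula does not cover a temperature term, and it loses its compact form when correlations act on both sides of the matrix.

This leaves the underlying question open: does a non-zero condensate alone force the Gaussian microscopic limit? We prove that it does for all smooth weights, whether or not they have any symmetry. To our knowledge, this is the first hard-edge universality theorem that assumes neither an invariance of the weight nor a representation in terms of independent entries.

In Sec. 2 we state the result and explain the idea. The proof is given in Sec. 3, with one Gaussian calculation deferred to Appendix A. Examples follow in Sec. 4, and Sec. 5 summarizes.

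## 2. Statement of the result and main idea

### 2.1. Weights and observables

Let $W$ be an $n\times(n+\nu)$ matrix with real, complex or quaternion entries, for $\beta=1,2,4$ respectively. The index $\nu\ge0$ is fixed. We write $x_1\le\dots\le x_n$ for the singular values, and
$$|W|^2=\sum_jx_j^2,\qquad \|W\|=x_n .$$
Gradients refer to the Euclidean norm $|\cdot|$. The chiral matrix
$$\mathcal D=\begin{bmatrix}0&W\\ W^\dagger&0\end{bmatrix}$$
has eigenvalues $\pm x_j$ and $\nu$ zero modes. We consider probability measures
$$P_n(dW)\propto\prod_{j=1}^nx_j^{\alpha}\;e^{-\beta nH_n(W)}\,dW ,\tag{2.1}$$
with fixed $\alpha\ge0$. For $N_{\rm f}$ massless quarks one has $\alpha=2\gamma N_{\rm f}$, where $\gamma=1$ for $\beta=1,2$ and $\gamma=2$ for $\beta=4$. Put $b=\beta(\nu+1)-1+\alpha$.

We call the weight **smooth** if there are constants $L\ge1$ and $R\in(2,\infty]$, independent of $n$, with the following properties. On the ball $\mathcal K=\{\|W\|<R\}$ the function $H=H_n$ is $C^1$ and
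$$|\nabla H(W)-\nabla H(W')|\le L\,|W-W'| .\tag{2.2}$$
If $R<\infty$, we also require
$$\|\nabla H\|\le L\ \text{ on }\mathcal K,\qquad P_n(\|W\|\le R-1)\to1 .\tag{2.3}$$
Finite $R$ serves to include polynomial potentials. The Gaussian weight is $H=|W|^2/2$, with $L=1$ and $R=\infty$.

Let $\Delta(x)=\prod_{i<j}(x_j^2-x_i^2)^\beta$. For $b'>-1$, let $\mathcal G_n(b',L)$ be the law on $0<x_1<\dots<x_n$ with density proportional to
$$\Delta(x)\prod_jx_j^{b'}e^{-\beta nLx_j^2/2}.$$
Changing $L$ only rescales this law. We use two known facts for $L=1$.

* The empirical distribution tends to the quarter-circle law, and $x_n\to2$ in probability [21].
* The sequence $(2nx_j)_{j\ge1}$ converges in finite-dimensional distributions to a sequence of positive, finite random variables [22].

For $b'=b$ we denote this limit by $\xi=(\xi_j)$. It is the **Bessel process**.

The macroscopic spectrum is $\mu_n=n^{-1}\sum_j\delta_{x_j}$, regarded as a measure on $[0,\infty]$. For any such measure put
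$$s_\mu(\eta)=\int\frac{\eta\,d\mu(x)}{x^2+\eta^2},\qquad\eta>0 .$$
We write $s=s_W$ for $s_{\mu_n}$.

The generating function of the supersymmetry method [20] is
$$\int dW\,e^{-\beta nH}\,\frac{\prod_{l=1}^{k_2}\det(\mathcal D-\kappa^{(2)}_l)}{\prod_{l=1}^{k_1}\det(\mathcal D-\kappa^{(1)}_l)},\qquad \operatorname{Im}\kappa_l^{(1)}\ne0 .$$
Let $k_2\ge k_1$ and $\alpha=2\gamma(k_2-k_1)$. Up to a constant and the explicit contribution of the zero modes, this integral equals
$$Z_n(\kappa)=\mathbb E\prod_{j=1}^n\varphi_\kappa(x_j),\qquad
\varphi_\kappa(x)=\left[\frac{\prod_l\big(1-(\kappa_l^{(2)}/x)^2\big)}{\prod_l\big(1-(\kappa_l^{(1)}/x)^2\big)}\right]^{\gamma},\tag{2.4}$$
where the expectation refers to (2.1).

### 2.2. The universality theorem

**Theorem.** *Let the weight be smooth. Suppose that $\mu_n$ converges in distribution to a possibly random measure $\mu$.*

1. *The condensate $\Sigma=\lim_{\eta\downarrow0}s_\mu(\eta)$ exists and is finite, almost surely.*
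2. *In the sense of finite-dimensional distributions,*
$$(\mu_n,\ 2nx_1,\ 2nx_2,\dots)\ \Longrightarrow\ (\mu,\ \xi_1/\Sigma,\ \xi_2/\Sigma,\dots).\tag{2.5}$$
*Here $\xi$ is independent of $\mu$, and $\xi_j/0=\infty$.*
3. *If $R=\infty$, or if the weight is supported in $\mathcal K$, then*
$$Z_n(\kappa/2n)\to\mathbb E\prod_{j\ge1}\varphi_{\Sigma\kappa}(\xi_j).\tag{2.6}$$

By compactness, $\mu_n$ always converges along subsequences. The theorem therefore describes all microscopic limits of smooth weights.

If the eigenvalues $\pm x_j$ have a limiting density $\rho$ that is continuous at the origin, then $\Sigma=\pi\rho(0)$. This is the Banks–Casher relation. For deterministic $\Sigma$, the right side of (2.6) is the Gaussian limit at the rescaled sources $\Sigma\kappa$. That is the limit which the zero-momentum chiral Lagrangian describes [2, 3, 20]. Massive quarks correspond to imaginary $\kappa^{(2)}_l$.

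### 2.3. Main idea

Averaging the weight over rotations gives a log-gas of singular values with an unknown many-body force. Condition (2.2) implies that, apart from a harmonic term, this force points away from the origin and increases with the index of the singular value. A Ward identity then shows that it can only deplete the density as one passes to smaller scales.

To exclude depletion, we exhibit a Gaussian component in $W$. We give $W$ a Gaussian momentum $G$ and run the Hamiltonian flow of $H$ for a time $\sqrt t$. The flow preserves the weight, and its endpoint is $A+\sqrt t\,G$ up to an error of norm $O(t^{3/2})$, with $A$ independent of $G$. The Gaussian term regularizes the spectrum on the scale $t$, which is much larger than the error. Iteration carries the condensate down to a scale $n^{-c}$, and the ordering of the forces carries it down to $1/n$. There, a comparison inequality identifies the limit.

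Several ingredients have well-known origins. The change of variables behind the Ward identity is Johansson's [23]; see also Ref. [24]. Approximation by ensembles with a Gaussian component is the strategy of Refs. [25, 26]. The flow is that of hybrid Monte Carlo [27], and the self-consistent equation for $A+\sqrt t\,G$ is due to Pastur and Biane [28]. Total positivity of Wishart eigenvalues goes back to Refs. [29, 30]. Conditioning on the outer particles of a log-gas is used in Refs. [31, 32].

## 3. Proof of the theorem

We condition $P_n$ on $\mathcal K$. By (2.3), this changes it by $o(1)$ in total variation. Constants $C,c$ do not depend on $n$, and $n$ is taken large.

We use the elementary bounds
$$|s'|\le\frac s\eta,\qquad|s''|\le\frac{6s}{\eta^2},\qquad\#\{x_j\le\eta\}\le2n\eta\, s(\eta),\qquad\frac1n\sum_{x_j\ge\eta}\frac1{x_j^2}\le\frac{2s(\eta)}\eta .\tag{3.1}$$
By the first bound, convergence of such a function as $\eta\to0$ or $\eta\to\infty$ may be checked along the geometric sequences of ratio $2^{1/m}$, $m\in\mathbb N$.

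### 3.1. Projection onto the singular values

Write $W=UxV$, where $x$ is rectangular diagonal and $U,V$ are orthogonal, unitary or unitary symplectic. On $0<x_1<\dots<x_n<R$ the singular values have the density
$$p(x)\propto\Delta(x)\prod_jx_j^b\;\exp\big[-\beta nL|x|^2/2+\beta n\Phi(x)\big],\tag{3.2}$$
where
$$\Phi(x)=\frac1{\beta n}\log\int dU\,dV\,\exp\big[\beta n\big(L|x|^2/2-H(UxV)\big)\big].$$
By (2.2) the exponent is convex in $x$. Hence $\Phi$ is convex on $(-R,R)^n$, by Hölder's inequality. It is also invariant under permutations and sign changes of the coordinates. Therefore the forces $f_j=\partial_j\Phi$ satisfy
$$0\le f_1\le f_2\le\dots\le f_n .\tag{3.3}$$

We write $q\preceq q'$ if every bounded, coordinatewise increasing function has expectation under $q$ at most that under $q'$.

**Lemma 1.** *Let $q\propto\Delta(x)\prod_jw(x_j)$ be a probability density on $0<x_1<\dots<x_K<r$.*

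*(a) If $\Psi$ is increasing and $q'\propto e^\Psi q$, then $q\preceq q'$. If $\Psi$ is decreasing, then $q'\preceq q$.*

*(b) If $q'$ has the same form as $q$, with $r'\ge r$ and a one-body weight $\tilde w$ such that $\tilde w/w$ is increasing on $(0,r)$, then $q\preceq q'$.*

*Proof.* Coordinatewise minima and maxima preserve the ordering. The mixed derivative of $\log(x_j^2-x_i^2)$ is positive, so
$$\Delta(x\wedge y)\Delta(x\vee y)\ge\Delta(x)\Delta(y).$$
Thus $q(x\wedge y)q(x\vee y)\ge q(x)q(y)$, and the FKG inequality gives (a). In case (b) we get $q(x\wedge y)q'(x\vee y)\ge q(x)q'(y)$, which implies $q\preceq q'$ by the Holley–Preston inequality. Both inequalities are proved for densities in Ref. [30]. ∎

### 3.2. Ward identity and existence of the condensate

Fix a smooth even function $0\le\chi\le1$ that equals $1$ on $[-\frac12,\frac12]$ and vanishes outside $[-1,1]$. Put
$$v_\eta(x)=\frac{x}{x^2+\eta^2},\qquad F(\eta)=\frac1n\sum_jf_j\,\chi(x_j)\,v_\eta(x_j).$$
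By (3.3), $F$ is non-negative and decreasing.

**Lemma 2.** *There is a random variable $B$, with $|B|\le C$ and not depending on $\eta$, such that for $1/n\le\eta\le1$*
$$s(\eta)^2+F(\eta)=B+e(\eta),\qquad\mathbb E|e(\eta)|\le C\Big(\eta+\frac1{n\eta}\Big).\tag{3.4}$$
*Moreover, $\mathbb E[s(\eta)^2+F(\eta)]\le C$. The same holds for $\mathcal G_n(b',L)$ with any $b'>-1$.*

*Proof.* For an odd function $v$, write $v_j=v(x_j)$ and
$$\mathcal A[v]=\sum_j\Big(v'(x_j)+b\frac{v_j}{x_j}\Big)+\beta\sum_{i<j}\Big(\frac{v_j-v_i}{x_j-x_i}+\frac{v_j+v_i}{x_j+x_i}\Big).$$
Direct calculation gives
$$\mathcal A[v_\eta]=\beta n^2s^2+(2-\beta)\sum_j\frac{\eta^2}{(x_j^2+\eta^2)^2}+(b-1)\sum_j\frac1{x_j^2+\eta^2}.\tag{3.5}$$
Take $v=\chi v_\eta$. The remainder $\tilde v_\eta=(1-\chi)v_\eta$ has a bounded derivative, and the derivative of $\tilde v_\eta-\tilde v_0$ is $O(\eta^2)$. Define
$$B=\frac{\mathcal A[\tilde v_0]}{\beta n^2}+\frac Ln\sum_j\chi(x_j),\qquad
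\mathcal W=\frac{\mathcal A[v]}{\beta n^2}+\frac1n\sum_j(f_j-Lx_j)v_j .$$
Then $|B|\le C$ and
$$\mathcal W=s^2+F-B+O\Big((1+s)\big(\eta+\tfrac1{n\eta}\big)\Big).\tag{3.6}$$

Since $v_\eta(x)=\operatorname{Re}(x-i\eta)^{-1}$, all divided differences of $v$ obey
$$\Big|\frac{v(x)-v(y)}{x-y}\Big|\le Ca(x)a(y),\qquad a(x)=1+(x^2+\eta^2)^{-1/2}.$$
For $|\epsilon|\le c\eta^2$, the substitution $x_j\mapsto x_j+\epsilon v_j$ is therefore a diffeomorphism of the domain of (3.2). We perform it in $\int p=1$ and use three bounds:
$$\log(1+y)=y+O(y^2),\qquad \Phi(x+\epsilon v)\ge\Phi(x)+\epsilon\sum_jf_jv_j,\qquad\sum_ja(x_j)^2\le2n\Big(1+\frac s\eta\Big).$$
The result is
$$\mathbb E\exp\Big[\epsilon\beta n^2\mathcal W-C\epsilon^2n^2\frac{1+s^2}{\eta^2}\Big]\le1 .\tag{3.7}$$

For fixed $n$ and $\eta$, the variable $s$ is bounded and $\mathcal W$ is bounded below. Jensen's inequality with $\epsilon\downarrow0$ gives $\mathbb E\mathcal W\le0$. By (3.6), $\mathbb E[s^2+F]\le C+C\,\mathbb Es$, and hence $\mathbb E[s^2+F]\le C$.

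Next, add the inequalities (3.7) for $\epsilon=\pm c\eta/n$ and apply Jensen's inequality again. This yields $n\eta\,\mathbb E|\mathcal W|\le C$. Together with (3.6), it proves (3.4). The Gaussian case is $\Phi=0$, with $b$ replaced by $b'$. ∎

Because $F$ decreases, (3.4) implies
$$s(\eta)^2\le s(\eta')^2+|e(\eta)|+|e(\eta')|,\qquad 1/n\le\eta<\eta'\le1 .\tag{3.8}$$
Letting $n\to\infty$, we find
$$\mathbb E\big(s_\mu(\eta)^2-s_\mu(\eta')^2\big)_+\le C\eta'.$$
Along a geometric sequence $\eta\downarrow0$, the non-negative numbers $s_\mu(\eta)^2$ thus have summable upward increments, almost surely. They converge to a finite limit, which proves part 1 of the theorem.

Summing the bound in (3.4) over dyadic $\eta$ also shows that
$$M_n=\sup_{\eta\ge1/n}s(\eta)\quad\text{is tight.}\tag{3.9}$$

The next lemma controls the quark determinants.

**Lemma 3.** *Let $a>0$ and $0<2r<b+1$. The variables*
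$$\Theta_n=\prod_j\Big(1+\frac a{n^2x_j^2}\Big)^r$$
*are uniformly integrable. Under the tilted law $P_n'\propto\Theta_nP_n$, the expectation of $s(1/n)$ is bounded.*

*Proof.* Let $\mathcal G=\mathcal G_n(b-2r,L)$. The tilted density is that of $\mathcal G$, conditioned on $x_n<R$, times an increasing function. The conditioning event has probability at least $1/2$. By Lemma 1(a), every non-negative decreasing function $h$ satisfies
$$\mathbb E'h\le2\,\mathbb E_{\mathcal G}h .$$
This applies to $h=s(1/n)$, which proves the last claim.

We have
$$\log\Theta_n\le C\,s(1/n)\,\big[1+\log\big(1+1/(nx_1)\big)\big].$$
So $\Theta_n$ is tight under $\mathcal G$, by Lemma 2 and Ref. [22]. As $\Theta_n$ is decreasing, for each $\delta>0$ there is $T$ with $P_n'(\Theta_n>T)\le\delta$. Equivalently,
$$\mathbb E[\Theta_n1_{\Theta_n>T}]\le\delta\,\mathbb E\Theta_n .$$
Taking $\delta=1/2$ bounds $\mathbb E\Theta_n$, and uniform integrability follows. To see that $\mathbb E\Theta_n$ is finite in the first place, run the same argument with $\min(\Theta_n,T')$ and let $T'\to\infty$. ∎

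### 3.3. A Gaussian component in every smooth weight

Let $G$ have density proportional to $e^{-\beta n|G|^2/2}$.

**Lemma 4.** *There is $t_0>0$ such that, for each $t\in[n^{-1/40},t_0]$, the following holds outside an event of probability $Cn^{-1/10}$. If $\|W\|\le R-1$, there is a matrix $A$ with*
$$\big|s(\eta)-s_A\big(\eta+ts(\eta)\big)\big|\le Ct^{1/8}\big(1+s(\eta)\big)\qquad\text{for all }t^{11/8}\le\eta\le1 .\tag{3.10}$$

*Proof. Step 1: regularizing the quark factor.* If $\alpha>0$, take $a=1$ and $r=\alpha/2$ in Lemma 3. If $\alpha=0$, take $P_n'=P_n$. Since $\Theta_n\ge1$, we have $P_n\le CP_n'$, so it suffices to work with $P'_n$. On $\mathcal K$ its density is proportional to $e^{-\beta n(H-J)}$, where
$$J=\frac\alpha{2\beta n}\sum_j\log(x_j^2+n^{-2}).$$
The singular values of $\nabla J$ are $(\alpha/\beta)\,nx_j/(1+n^2x_j^2)$. Therefore $\|\nabla J\|\le C$ and $|\nabla J|^2\le Cs(1/n)$. In particular, $\mathbb E'|\nabla J|\le C$.

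*Step 2: the flow.* Consider
$$\ddot W=-\nabla H(W)+\nabla J(W),\qquad\dot W_0=G,$$
up to time $\tau=\sqrt t$. As long as it stays in $\mathcal K$, this flow preserves the product of $P_n'$ and the Gaussian momentum distribution. This follows from Liouville's theorem and conservation of energy. For $R=\infty$ the flow is global, and we let $\mathcal S$ be the whole phase space.

For $R<\infty$, consider final points with $\|W_\tau\|\le R-1$ and $\|\dot W_\tau\|\le3$. The restriction on the momentum costs probability at most $e^{-cn}$. By (2.3), the backward trajectory stays in $\{\|W\|\le R-\frac12\}$ if $t_0$ is small. Let $\mathcal S$ be the set of initial points obtained in this way.

In both cases it suffices to bound the probability that $(W_0,G)\in\mathcal S$ and $W_\tau$ violates the claim.

*Step 3: separating the Gaussian.* Let $g$ be $\nabla H$ composed with the nearest-point projection onto the convex set $\{\|W\|\le R-\frac12\}$. For $R=\infty$ simply put $g=\nabla H$. Then $g$ is globally $L$-Lipschitz. Let $\widehat W$ solve $\ddot{\widehat W}=-g(\widehat W)$ with the same initial data, and assume $L\tau^2\le1$.

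On $\mathcal S$, comparison of the two integral equations gives
$$|W_\tau-\widehat W_\tau|\le2\tau\int_0^\tau|\nabla J(W_u)|\,du .$$
By measure preservation and Markov's inequality, this is at most $n^{1/10}$ outside probability $Cn^{-1/10}$.

Now fix $W_0$. The integral equation shows that $\widehat W_u$ is a $2\tau$-Lipschitz function of $G$ for $u\le\tau$. Hence
$$D(G)=\widehat W_\tau-\tau G=W_0-\int_0^\tau(\tau-u)\,g(\widehat W_u)\,du$$
is $L\tau^3$-Lipschitz. Put $A=\mathbb E_GD(G)$, which depends on $W_0$ only.

For unit vectors $y,y'$, Gaussian concentration gives
$$\mathbb P\big(\operatorname{Re}y^\dagger(D-A)y'>\lambda\big)\le\exp\Big[-\frac{\beta n\lambda^2}{2L^2\tau^6}\Big].$$
A union bound over $\frac14$-nets of the two unit spheres, which have at most $e^{Cn}$ elements, yields $\|D-A\|\le C\tau^3$ outside probability $e^{-n}$. We have obtained
$$W_\tau=A+\sqrt t\,G+E_1+E_2,\qquad\|E_1\|\le Ct^{3/2},\qquad|E_2|\le n^{1/10}.\tag{3.11}$$

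*Step 4: the spectrum.* Let $t^{11/8}\le\eta\le1$, so that $\eta\ge n^{-1/20}$. By Weyl's inequality, $E_1$ changes $\log s(\eta)$ by at most $\|E_1\|/\eta\le Ct^{1/8}$. By Mirsky's inequality, $E_2$ changes $s(\eta)$ by at most $|E_2|/(\sqrt n\,\eta^2)\le n^{-3/10}$.

Put $u=\mathbb E_Gs_{A+\sqrt tG}(\eta)$. Appendix A shows that
$$|u-s_A(\eta+tu)|\le Cn^{-3/4},\qquad|s_{A+\sqrt tG}(\eta)-u|\le n^{-1/2}.\tag{3.12}$$
The second bound holds for all these $\eta$ at once, outside probability $e^{-\sqrt n}$. Consequ, with $s=s_{W_\tau}(\eta)$,
$$|s-u|\le C\big(t^{1/8}s+n^{-1/4}\big).$$
The numbers $\eta+tu$ and $\eta+ts$ then differ by at most a factor $2$. Between them, (3.1) and (3.12) give
$$|s_A'|\le C\,\frac{u+n^{-3/4}}{\eta+tu}\le \frac Ct .$$
Replacing $u$ by $s$ in the first bound of (3.12) proves (3.10). ∎

The following deterministic lemma passes from one scale to the next.

**Lemma 5.** *Fix $0<\delta<M$. For sufficiently small $\epsilon_0>0$ there are $t_1>0$ and $C$ with the following property. Suppose that $\sigma\in[\delta,M]$, that $t\le t_1$, that (3.10) holds, and that $|s-\sigma|\le\epsilon_0$ on $[t^{5/4},Mt]$. Then*
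$$|s(\eta)-s(t^{5/4})|\le Ct^{1/8}\qquad\text{for }t^{11/8}\le\eta\le t^{5/4}.$$

*Proof.* Put $\psi(w)=s_A(tw)$ and $w(\eta)=\eta/t+s(\eta)$. For small $t$, as $\eta$ runs over $[t^{5/4},\sigma t]$, the values $w(\eta)$ cover $[\sigma+2\epsilon_0,\,2\sigma-\epsilon_0]$. By (3.10), $|\psi-\sigma|\le2\epsilon_0$ on this interval.

By (3.1), $|\psi''|\le C$ on $[\sigma/2,2\sigma]$. The mean value theorem on $[\sigma+2\epsilon_0,\sigma+2\epsilon_0+\sqrt{\epsilon_0}]$ gives a point where $|\psi'|\le4\sqrt{\epsilon_0}$. For small $\epsilon_0$ we conclude that
$$|\psi'(w)|\le\tfrac12\qquad\text{for }|w-\sigma|\le3\epsilon_0 .$$

Now let $\eta$ decrease from $t^{5/4}$, and put $d=|s(\eta)-s(t^{5/4})|$. As long as $d\le\epsilon_0$, we have $|w(\eta)-\sigma|\le3\epsilon_0$. Two applications of (3.10) then give
$$d\le\tfrac12(d+t^{1/4})+Ct^{1/8}.$$
Thus $d\le Ct^{1/8}<\epsilon_0$. By continuity, this persists down to $\eta=t^{11/8}$. ∎

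From now on we use a Skorokhod coupling in which $\mu_n\to\mu$ almost surely. Fix $\delta$, $M$ and $\epsilon\le\epsilon_0$, and work on the event $\delta\le\Sigma\le M$.

If $\eta_1$ is small and then $n$ is large, part 1 gives $|s-\Sigma|\le\epsilon/2$ on $[\eta_1,M\eta_1^{4/5}]$, outside an event of arbitrarily small probability. Define
$$\eta_{k+1}=\eta_k^{11/10},\qquad t_k=\eta_k^{4/5}.$$
Apply Lemmas 4 and 5 with $t=t_k$ and $\sigma=\Sigma$, for as long as $t_k\ge n^{-1/40}$. Step $k$ extends the estimate from $\eta_k$ to $\eta_{k+1}$ and adds an error $C\eta_k^{1/10}$. For small $\eta_1$, these errors sum to less than $\epsilon/2$.

There are $O(\log\log n)$ steps, so the exceptional probabilities in Lemma 4 sum to $o(1)$. The last step reaches a scale below $n^{-1/32}$. Hence
$$\sup_{n^{-1/32}\le\eta\le n^{-1/100}}|s(\eta)-\Sigma|\to0\quad\text{in probability on }\{\Sigma>0\}.\tag{3.13}$$

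### 3.4. From the mesoscopic to the microscopic scale

Put $y=n^{-1/40}$ and $\eta_+=n^{-1/100}$, and let
$$\bar f=\max\{f_j:\ x_j\le y\},$$
with $\bar f=0$ if the set is empty. We use the formula
$$-F'(\eta)=\frac1n\sum_jf_j\,\chi(x_j)\,\frac\eta{x_j^2+\eta^2}\,\frac{2x_j}{x_j^2+\eta^2}.\tag{3.14}$$

Suppose that $M_n\le M$ and that $s\ge\delta$ on $[y,\eta_+]$. Set $\theta=\delta/(8M)$ and take $\eta\in[y/\theta,\eta_+]$. By (3.1), the points below $\theta\eta$ contribute at most $2\theta M$ to $s(\eta)$, and so do the points above $\eta/\theta$. The points in $[\theta\eta,\eta/\theta]$ therefore contribute at least $\delta/2$.

At these points $\chi=1$, and $f_j\ge\bar f$ by (3.3). Also $2x_j/(x_j^2+\eta^2)\ge\theta/\eta$. Thus
$$-F'(\eta)\ge\frac{\delta\theta}{2\eta}\,\bar f,\qquad\text{and so}\qquad F(y)-F(\eta_+)\ge c(\delta,M)\,\bar f\log n .\tag{3.15}$$
By (3.4) and (3.13), $F(y)-F(\eta_+)\to0$ in probability on $\{\Sigma>0\}$. Using (3.9), we obtain
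$$\bar f\log n\to0\quad\text{in probability on }\{\Sigma>0\}.\tag{3.16}$$

Next put $\eta_-=n^{-1/32}$ and split $F(1/n)-F(\eta_-)$ at $x_j=y$. For $x_j\le y$, use (3.14) and $2x/(x^2+\eta^2)\le1/\eta$. For $x_j>y$, use $v_{1/n}-v_{\eta_-}\le(\eta_-/y)^2v_{1/n}$. This gives
$$0\le F(1/n)-F(\eta_-)\le\bar fM_n\log n+(\eta_-/y)^2F(1/n).$$
The right side tends to zero in probability on $\{\Sigma>0\}$. For fixed $T\ge1$, equations (3.4) and (3.13) now give
$$s(T/n)^2=\Sigma^2+e(T/n)+o(1)\quad\text{on }\{\Sigma>0\}.$$
On $\{\Sigma=0\}$, use (3.8), letting first $n\to\infty$ and then $\eta'\to0$. It gives $s(T/n)^2\le|e(T/n)|+o(1)$. Altogether,
$$\limsup_{n\to\infty}\mathbb E\min\big(1,|s(T/n)^2-\Sigma^2|\big)\le C/T .\tag{3.17}$$

### 3.5. The microscopic limit

Write $z_j^{(n)}=nx_j$. Pass to a subsequence along which $(\mu_n,z^{(n)})$ converges in distribution to $(\mu,z)$, with $z\in[0,\infty]^{\mathbb N}$. It suffices to identify this limit.

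Lemma 3 gives $z_1>0$. By (3.1) and Lemma 2, the number of points below any fixed $T$ is tight, and
$$\mathbb E\sum_{z_j^{(n)}\ge T}\big(z_j^{(n)}\big)^{-2}\le C/T .\tag{3.18}$$
Hence $s(T/n)$ converges, jointly with the other variables, to
$$s_\infty(T)=\sum_j\frac{T}{z_j^2+T^2}.$$
By (3.17) and the Borel–Cantelli lemma along geometric sequences, $s_\infty(T)\to\Sigma$ almost surely as $T\to\infty$.

The Tauberian theorem for Stieltjes transforms [33] states that $\int dN(\lambda)/(\lambda+w)\sim cw^{-1/2}$, for increasing $N$, implies $N(\lambda)\sim(2c/\pi)\lambda^{1/2}$. It yields
$$z_j\sim\frac{\pi j}{2\Sigma}\quad(j\to\infty)\qquad\text{on }\{\Sigma>0\}.\tag{3.19}$$

Fix $K$ and condition on the outer points $z^{(n)}_l$, $l>K$. By (3.2), the first $K$ points have a density proportional to $e^\Psi\pi_K^{(n)}$, where
$$\pi_K^{(n)}(u)\propto\Delta(u)\prod_{j\le K}u_j^b\,e^{-\beta Lu_j^2/2n}\prod_{l>K}\Big(1-\frac{u_j^2}{(z_l^{(n)})^2}\Big)^\beta\tag{3.20}$$
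on $0<u_1<\dots<u_K<z^{(n)}_{K+1}$, and
$$\Psi=\beta n\big[\Phi(x)-\Phi(0,\dots,0,x_{K+1},\dots,x_n)\big].$$
The function $\Psi$ is non-negative and increasing in the first $K$ points.

*Vanishing condensate.* For $Q\ge1$, consider the event
$$\mathcal O=\Big\{z^{(n)}_{K+1}\ge QK,\quad\sum_{l>K}\big(z_l^{(n)}\big)^{-2}\le\frac1{Q^2K}\Big\}.$$
It depends only on the outer points. By (3.1), it holds whenever $s(QK/n)\le1/(2Q)$.

On $\mathcal O$, use the variable $w=u/(QK)$. Remove the factor $w^b$ from the one-body weight in (3.20). For $0<w<\frac12$ and large $n$, what remains has logarithmic derivative at least $-25\beta Kw$. By Lemma 1(a) and (b), the conditional law of the inner variables $w_j$ dominates $\mathcal G_K(b,25)$ conditioned on $w_K<\frac12$. For large $K$ the conditioning event has probability at least $1/2$. Hence, for every $\zeta>0$,
$$\mathbb P\big(z_1^{(n)}\le\zeta,\ \mathcal O\big)\le2\,\mathbb P_{\mathcal G_K(b,25)}\big(Kw_1\le\zeta/Q\big).$$
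Let $n\to\infty$, then $K\to\infty$, then $Q\to\infty$. The right side tends to zero by Ref. [22]. On $\{\Sigma=0\}$, the probability of $\mathcal O^c$ tends to zero because $s_\infty(T)\to0$. Therefore $z_1=\infty$ almost surely on $\{\Sigma=0\}$.

*Positive condensate.* On $\{\Sigma>0\}$ the variable $z_{K+1}^{(n)}$ is tight, so $x_K\le y$ with probability tending to one. Convexity and (3.16) give
$$0\le\Psi\le\beta n\sum_{j\le K}f_jx_j\le\beta K\bar f\,z^{(n)}_{K+1}\to0$$
in probability on this event. Since $\Psi\ge0$, the law $\pi_K^{(n)}$ is at least $e^{-\Psi}$ times the true conditional law. Their total variation distance is thus at most $\mathbb E[1-e^{-\Psi}\mid\text{outer points}]$.

Let $\pi_K(\cdot\mid z)$ be the law (3.20) with $z^{(n)}$ replaced by $z$ and without the exponential factor. By (3.18), $\pi_K^{(n)}$ converges to it whenever $z_{K+1}<\infty$.

Test the conditional law against $\phi(\mu_n)$ times a compactly supported continuous function of $z_{K+1}^{(n)}$, with $\phi$ bounded and continuous. Removing the $K$ inner points from $\mu_n$ has a negligible effect on $\phi(\mu_n)$. Pass to the limit and then remove the cutoff. Since $z_{K+1}<\infty$ exactly when $\Sigma>0$, we obtain
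$$\mathbb E\big[\phi(\mu)1_{\Sigma>0}\,h(z_1,\dots,z_K)\big]=\mathbb E\big[\phi(\mu)1_{\Sigma>0}\,\pi_K(h\mid z)\big]\tag{3.21}$$
for every bounded continuous $h$.

The Gaussian weight is smooth and has $\Sigma=1$. So (3.19) and (3.21) also hold for $z^0=\xi/2$, which we take independent of $(\mu,z)$. By (3.19),
$$\Sigma z_l/z_l^0\to1\quad\text{almost surely on }\{\Sigma>0\}.$$

The laws $\pi_K(\cdot\mid z)$ have two useful properties. They are covariant under dilations. They are also increasing in the outer configuration, by Lemma 1(b), because $(1-u^2/\tilde z^2)/(1-u^2/z^2)$ increases in $u$ when $z\le\tilde z$.

Let $h$ be a bounded, continuous, increasing function of a fixed number of points, and let $\epsilon>0$. On $\{\Sigma>0\}$, for all sufficiently large $K$, we have $z_l\le(1+\epsilon)z^0_l/\Sigma$ for every $l>K$. Consequently
$$\pi_K(h\mid z)\le\pi_K\Big(h\big(\tfrac{1+\epsilon}\Sigma\,\cdot\big)\ \Big|\ z^0\Big).$$
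Average over $z^0$, using (3.21) for the Gaussian, and insert the result into (3.21) with $\phi\ge0$. Letting $K\to\infty$ and then $\epsilon\to0$ gives
$$\mathbb E\big[\phi(\mu)1_{\Sigma>0}\,h(z)\big]\le\mathbb E\big[\phi(\mu)1_{\Sigma>0}\,h(z^0/\Sigma)\big].$$
The same argument with $1-\epsilon$ gives the reverse inequality. Such test functions determine the joint law, so part 2 of the theorem is proved.

*The generating function.* The function $\varphi_\kappa(u)$ is $O(u^{-\alpha})$ at zero and $1+O(u^{-2})$ at infinity. It has no poles for $u>0$. Choose $r$ with $\alpha<2r<b+1$. For sufficiently large $a$,
$$|\varphi_\kappa(2u)|\le(1+a/u^2)^r\qquad\text{for all }u>0 .$$
By part 2 and (3.18), the product $\prod_j\varphi_\kappa(2z_j^{(n)})$ converges in distribution to $\prod_j\varphi_{\Sigma\kappa}(\xi_j)$. It is uniformly integrable by Lemma 3. This proves part 3. ∎

## 4. Some examples

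The theorem has a useful consequence: **for a smooth weight, tightness of $nx_1$ implies $\Sigma>0$ almost surely, and hence Bessel statistics.** A crude upper bound on the smallest singular value therefore determines its limit law, with the scale fixed by the macroscopic density.

### 4.1. One-sided invariant and two-sided correlated ensembles

The weights of Ref. [20] have the form $H=h(W^\dagger W)$. Suppose such a weight is smooth, and that $h(X)-c\operatorname{tr}X$ is increasing in the matrix order for some $c>0$. The singular value density is then that of $\mathcal G_n(b,2c)$ times a decreasing function. By Lemma 1(a), $nx_1$ is tight, so Bessel statistics hold.

Now take $\alpha=0$ and $W=AXB$. Here $A$ and $B$ are deterministic correlation matrices with bounded norms and bounded inverses, and $X$ has the quartic weight
$$H(X)=\sum_j\Big(\frac g4x_j^4+\frac m2x_j^2\Big),\qquad g>0 .$$
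The weight of $W$ satisfies (2.2) and the gradient bound in (2.3) on every ball. The norm of $X$ is bounded with probability tending to one, so the weight of $W$ is smooth.

The limiting density of $X$ is positive at the origin exactly when $m>-2\sqrt g$ [34]. The ratios $x_j(W)/x_j(X)$ are bounded above and below. Hence $W$ has Bessel statistics for $m>-2\sqrt g$, and no singular values on the scale $1/n$ otherwise. This holds for all three $\beta$ and requires no group integral.

### 4.2. Lorentz ensembles

Consider the weight $\prod_j(\Gamma^2+x_j^2)^{-\beta n\theta_n}$, assumed normalizable, with $\theta_n\to\theta\ge1$. The function $x\mapsto\log(\Gamma^2+x^2)$ has a bounded second derivative. By the convexity theorem for spectral functions [35], condition (2.2) holds with $R=\infty$.

The variables $x_j^2/(\Gamma^2+x_j^2)$ form a Jacobi ensemble, whose limiting density gives
$$\Sigma=\frac{\sqrt{2\theta-1}}{\Gamma}.$$
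Heavy tails, which occur at $\theta=1$, therefore leave the statistics on the scale $\Gamma/n$ unchanged. The non-universal limit in Ref. [20] is taken at fixed $n\Gamma^2$ and $n\kappa$. It probes a scale much larger than this level spacing.

### 4.3. Weights without symmetry

Condition (2.2) is preserved under sums and, for $R=\infty$, under substitutions $W\mapsto AWB+T$ with bounded $A$ and $B$. The matrix $T$ is an external source, such as a temperature term. The following are all admissible with $R=\infty$:

* Gaussian weights with arbitrary mean and arbitrary correlations between the entries, provided the inverse covariance is $O(n)$;
* entrywise terms $n^{-1}\sum_{i,j}\phi(\sqrt nW_{ij})$, where $\phi$ has a bounded Hessian;
* spectral terms $\sum_j\phi\big(x_j(AWB+T)\big)$, where $\phi$ is even and $\phi''$ is bounded.

Traces of non-commutative polynomials in $W$, $W^\dagger$ and bounded matrices are admissible whenever $\|W\|$ stays bounded with probability tending to one. The same holds for $n$ times a smooth function of finitely many normalized traces of this kind. If several phases coexist, $\Sigma$ may be random, and (2.5) is a mixture of Bessel processes.

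One may also couple $W$ to further fields $Y\in\mathbb R^D$, with arbitrary $D$, provided $\nabla H(W,Y)$ is globally $L$-Lipschitz. Only two changes are needed in the proof. The integral defining $\Phi$ includes $Y$, which preserves convexity. In Lemma 4, the field $Y$ evolves as well, and one conditions on its initial position and momentum.

### 4.4. Two weights for which the conclusion fails

First, multiply the Gaussian weight by $\prod_j(x_j^2+n^{-2})$ and count this factor as part of $H$. Then $L$ is of order $n$, while $\mu$ is unchanged. The limiting conditional density in (3.21) acquires the factor $\prod_j(1+u_j^2)$. So the limit is not the Bessel process.

Second, a one-sided bound on the second derivatives does not suffice. Take
$$H=\frac{|W|^2}2-\frac1{\log n}\sum_jx_j .$$
Then $|W|^2/2-H$ is convex and $\mu$ is the quarter-circle law. Lemma 2 holds with $f_j=1/\log n$.

Suppose (2.5) were true. Then $s(T/n)$ and $s(\eta_0)$ would both be close to $1$ for large $T$ and small $\eta_0$. By (3.4), the difference $F(T/n)-F(\eta_0)$ would be arbitrarily small, and $s\ge\frac14$ would hold on all intermediate scales with high probability. The argument for (3.15) then bounds this same difference below by a positive constant, a contradiction.

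## 5. Summary and Conclusions

For smooth weights, the macroscopic level density at the origin determines the microscopic spectrum in all three chiral ensembles. The condensate always exists. A positive condensate gives the Bessel process and the Gaussian limit of the generating function, and a vanishing one leaves the scale $1/n$ empty.

The key step is the decomposition (3.11): every smooth weight contains a Gaussian component, up to an error far below the scale that this component regularizes. The ordering of the effective forces then connects the mesoscopic and microscopic scales. Neither step needs a symmetry of the weight. This is why two-sided correlations and external sources, which obstruct the projection formula of Ref. [20], cause no difficulty.

The theorem gives no rate of convergence, and it does not describe the larger scales that become relevant when $\Sigma=0$. It does not cover weights without a density, such as discrete entries or lattice gauge fields, or Dirac operators at non-zero chemical potential.

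## Appendix A. Derivation of Eq. (3.12)

Fix $A$ and put $u(t,\eta)=\mathbb E\,s_{A+\sqrt tG}(\eta)$, for $t\le1$ and $\eta\ge n^{-1/20}$. The heat equation gives
$$\partial_tu=\frac1{2\beta n}\,\mathbb E\,\nabla^2s .$$
The radial part of the Laplacian sends $\frac12\sum_j\log(x_j^2+\eta^2)$ to $\mathcal A[v_\eta]$, with $b$ replaced by $\beta(\nu+1)-1$. The $\eta$-derivative of this function is $ns$. Differentiating (3.5) therefore yields
$$\partial_tu=\mathbb E[s\,\partial_\eta s]+O\Big(\frac1{n\eta^3}\Big).$$

By Mirsky's inequality, $s$ and $\partial_\eta s$ are Lipschitz functions of the matrix, with constants $C/(\sqrt n\,\eta^2)$ and $C/(\sqrt n\,\eta^3)$. The Gaussian Poincaré inequality bounds their covariance by $C/(n^2\eta^5)$. Hence
$$\partial_tu=u\,\partial_\eta u+O\Big(\frac1{n\eta^3}\Big).$$

Solve $d\eta(r)/dr=-u(r,\eta(r))$ backwards from $\eta(t)=\eta$. Then $\eta(r)\ge\eta$ for $r\le t$, and $u(r,\eta(r))$ is constant up to $O(1/(n\eta^3))$. It follows that
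$$u(t,\eta)=s_A(\eta(0))+O\Big(\frac1{n\eta^3}\Big),\qquad\eta(0)=\eta+tu(t,\eta)+O\Big(\frac1{n\eta^3}\Big).$$
Since $|s_A'|\le\eta^{-2}$ on $[\eta,\infty)$, we obtain
$$|u-s_A(\eta+tu)|\le\frac C{n\eta^5}\le Cn^{-3/4}.$$

Finally, Gaussian concentration gives
$$\mathbb P\big(|s-u|>\tfrac12n^{-1/2}\big)\le2e^{-cn\eta^4}\le2e^{-cn^{4/5}}.$$
A union bound over a grid of spacing $1/n$ in $[n^{-1/20},1]$, together with $|s'|\le\eta^{-2}$, proves the second bound in (3.12).
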